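\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ov}[2]{\langle #1,#2\rangle}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title{The largest fluctuations of the chromatic number of a dense random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how large the fluctuations of the chromatic number of $G_{n,p}$ can be. For every fixed $p<1-\ee^{-2}$, and in particular for $p=1/2$, we prove that its standard deviation is $O(\sqrt n\log\log n/\log^3n)$. This order is attained exactly when the expected number of largest independent sets is of order $n/\log^2n$. The result improves the bounds $\sqrt n$ of Shamir and Spencer and $\sqrt n/\log n$ of Alon to the optimal one, conjectured by Heckel and Riordan.
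\end{abstract}

\section{Introduction}

This paper concerns the \emph{concentration} of the chromatic number of a dense random graph. Let $G=G_{n,p}$ be the graph on $[n]=\{1,\dots,n\}$ in which each pair of vertices is an edge with probability $p$, independently of the others. The parameter $0<p<1-\ee^{-2}$ is fixed and $n\to\infty$. We set
\[
q=1-p,\qquad b=1/q,\qquad h=\tfrac12\log b ,
\]
so that our assumption reads $0<h<1$. Logarithms are natural and constants may depend on $p$.

Let $\chi=\chi(G)$ be the least number of independent sets needed to partition $[n]$. Its variance is expected to oscillate strongly with $n$, and we ask for the best bound that holds for every $n$. The answer is
\[
V_n=\frac{n(\log\log n)^2}{(\log n)^6}.
\]

\subsection*{Related work and proof technique}

Bollob\'as \cite{B88} proved that $\chi\sim n/(2\log_bn)$ with high probability, and Heckel \cite{H18} located $\chi$ up to an error $o(n/\log^2n)$. The study of its concentration began with Shamir and Spencer \cite{SS}, whose martingale argument bounds the fluctuations by $O(\sqrt n)$. Alon improved this to $O(\sqrt n/\log n)$, see \cite[\S7.9, Exercise 3]{AS} and Scott \cite{Sc}. Surya and Warnke \cite{SW} extended the improvement to sparser graphs. To our knowledge, Alon's bound has remained the best one valid for all $n$.

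Erd\H{o}s and Bollob\'as asked for the true size of the fluctuations, see \cite{B04}. The first lower bound is due to Heckel \cite{H21}. Heckel and Riordan \cite{HR} showed that the fluctuations are at least $n^{1/2-o(1)}$ for infinitely many $n$. For $p=1/2$, their Theorem 8 and a theorem of Heckel and Panagiotou \cite{HP} give $\limsup\var(\chi)/V_n>0$, although the argument does not identify the relevant values of $n$. Heckel and Riordan conjectured \cite[Conjecture 11]{HR} that, for $p\le1-\ee^{-2}$,
\begin{equation}\label{conj}
0<\limsup_{n\to\infty}\var(\chi)/V_n<\infty .
\end{equation}
This is a different question from the Zigzag Conjecture \cite[Conjecture 10]{HR}. The latter ignores factors $n^{o(1)}$, and at the worst values of $n$ its upper bound is already implied by \cite{SS}.

Our variance inequality has a parallel in the work of Bordenave, Lugosi and Zhivotovskiy \cite{BLZ} on the top eigenvector of a Wigner matrix. Building on Chatterjee \cite{C05,C14}, they express the variance of an optimum through the overlaps between the optimizers before and after a part of the input is resampled. A small variance then forces small overlaps. We use a similar relation, given by the martingale decomposition, in the opposite direction, and bound the overlaps by a relative entropy that measures the inaccuracy of the first moment method. This step resembles the entropic proof of Chang's inequality \cite{IMR}. For convex functions of Gaussian vectors, related inequalities are due to Valettas \cite{Va} and Chen \cite{Ch}.

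To obtain the exact logarithmic factors, we reduce $\chi$ to a weighted count of packings of large independent sets. That such sets govern the fluctuations was predicted in \cite{HR,HP}. When $p\to1$, a reduction to a packing number appears in Yan \cite{Y}. Our reduction uses the planting trick of Achlioptas and Coja-Oghlan \cite{AC}, in the way it is used by Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ}. Colouring profiles, the role of partial colourings, and the division of overlaps into three ranges are taken from \cite{H18,HP}. All the estimates that we need are proved below.

\subsection*{Result}

Our first result is the upper bound in \eqref{conj}.

\begin{theorem}\label{t1}
Let $0<p<1-\ee^{-2}$. There is a constant $C$ such that, for all $n\ge3$,
\[
\var\big(\chi(G_{n,p})\big)\le C\,\frac{n(\log\log n)^2}{(\log n)^6}.
\]
\end{theorem}

The second identifies the values of $n$ for which this is sharp. Let $\mu_u=\binom nu q^{\binom u2}$ be the expected number of independent sets of size $u$. Let $t(n)$ be the largest $u$ with $\mu_u\ge\sqrt n$, and put $D_n=\mu_{t(n)}(\log n)^2/n$.

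\begin{theorem}\label{t2}
Let $0<p<1-\ee^{-2}$ and let $n\to\infty$ along any sequence. If $D_n$ stays bounded away from $0$ and $\infty$, then $\var(\chi)=\Theta(V_n)$. If $D_n\to0$ or $D_n\to\infty$, then $\var(\chi)=o(V_n)$.
\end{theorem}

For $u=O(\log n)$, increasing $n$ by one multiplies $\mu_u$ by $1+o(1)$. Hence $D_n\to1$ along some sequence, and \eqref{conj} follows for all $p<1-\ee^{-2}$.

Here is a heuristic for the value of $V_n$, along the lines of \cite{HR}. When $D_n$ is of order one, there are about $n/\log^2n$ largest independent sets, and each meets a bounded number of the others. The first moment calculation would prefer to use $n/\log n$ of them. Because of this shortage, one more set multiplies the number of colourings by about $\log n$. The logarithm of the number of colourings should therefore fluctuate by $(\sqrt n/\log n)\log\log n$. One more colour increases it by about $\log^2n$, and the ratio of these two quantities is $\sqrt{V_n}$.

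The inequality behind the proof has the form
\[
\var(\log\mathcal Z)\lesssim\Lambda^2K .
\]
Here $\mathcal Z$ is a weighted count of packings, $\Lambda$ bounds the effect of one edge on $\log\mathcal Z$, and $K$ is the logarithm of the factor by which the first moment overestimates the number of packings. In the worst case $\Lambda\asymp\log\log n$ and $K=O(n/\log^2n)$.

\medskip\noindent{\bf Remark.} Conjecture 11 of \cite{HR} also includes the value $p=1-\ee^{-2}$, and it further predicts that $\var(\chi)/V_n$ converges when $D_n$ has a finite positive limit. We do not prove these two statements.
\medskip

Section \ref{s2} contains the general variance inequality. Section \ref{s3} collects the results on packings and colourings to which it is applied. Theorems \ref{t1} and \ref{t2} are proved in Sections \ref{s4} and \ref{s5}.

\section{Variance and overlap}\label{s2}

A \emph{family} $\sigma$ is a collection of disjoint non-empty subsets of $[n]$, called its classes. We write $|\sigma|$ for the number of classes and $\hat\sigma$ for the set of pairs that lie inside a class. The overlap of two families is $\ov\sigma\pi=|\hat\sigma\cap\hat\pi|$. A family is \emph{independent} in $G$ if $\hat\sigma$ contains no edge of $G$. A colouring is an independent family that covers $[n]$. We denote by $G+e$ and $G-e$ the graphs in which the pair $e$ is made an edge or a non-edge, and by $G-\hat\sigma$ the graph in which all pairs of $\hat\sigma$ are made non-edges.

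Suppose that, given $G$, we choose a family $S$ that is independent in $G$, according to a law $P_G$. For a probability distribution $Q$ on families, define
\begin{equation}\label{K}
K=\E\log\frac{P_G(S)}{Q(S)\,b^{|\hat S|}} .
\end{equation}
Fix an order on the pairs. Let $G^{[e]}$ be obtained from $G$ by resampling $e$ and all later pairs, and draw $S^{[e]}$ from $P_{G^{[e]}}$ with fresh randomness.

\begin{lemma}\label{lvar}
We have
\begin{equation}\label{chaos}
\sum_e\PP\big(e\in\hat S\cap\hat S^{[e]}\big)\le\frac K{2p^2}.
\end{equation}
Moreover, let $f$ be a real function of graphs. Assume that, for a constant $\Lambda$ and random variables $\xi_e\ge0$,
\[
|f(G+e)-f(G-e)|\le\Lambda\,P_{G-e}(e\in\hat S)+\xi_e\qquad\text{for all }e .
\]
Then
\[
\var(f(G))\le\frac{\Lambda^2K}{pq}+\sum_e\E\xi_e^2 .
\]
\end{lemma}

The proof is given in Section \ref{s41}.

\section{Random graph results}\label{s3}

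It suffices to prove both theorems along subsequences. Write $(x)_j=x(x-1)\cdots(x-j+1)$ and
\[
d_u=u!\,b^{\binom u2},\qquad \mu_u(n')=(n')_u/d_u ,
\]
so that $\mu_u=\mu_u(n)$. We have $t(n)\sim h^{-1}\log n$ and
\begin{equation}\label{ratio}
\frac{\mu_{u-1}}{\mu_u}=\frac{u\,b^{u-1}}{n-u+1}\le n^{1+o(1)}\qquad(u\le t(n)+1),
\end{equation}
with equality when $u\sim t(n)$. Thus, after passing to a subsequence and taking $a=t(n)$ or $a=t(n)-1$, we may assume from now on that
\[
\mu:=\mu_a=n^{1+\vartheta+o(1)}\qquad\text{for a constant }\vartheta\in[0,1).
\]
Note that $b^a=n^{2+o(1)}$. Set $N=n/a^2$ and $D=\mu/N$. We also assume that $D$ has a limit in $[0,\infty]$. If $\vartheta=0$, then $a=t(n)$ and $D\asymp D_n$. If $\vartheta>0$, then $D\to\infty$, and $D_n$ has no finite positive limit point.

An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is $1-n^{-\omega(1)}$. An asymptotic statement proved for every sequence of admissible parameters holds uniformly in them, as one may choose the worst parameters for each $n$.

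We will need the estimate
\begin{equation}\label{pairs}
\sum_{j=2}^{a-1}\binom aj^2\frac1{\mu_j}\le n^{-2+o(1)} .
\end{equation}
Indeed, the $j$-th term is at most $(2a^2b^{(j-1)/2}/n)^j$. This is $n^{-j+o(1)}$ for $j\le100$, and at most $n^{-0.04j}$ for $100<j<0.95a$. For $j\ge0.95a$, use $\binom aj\le a^{a-j}$ and $\mu_j\ge\mu_{a-1}n^{0.8(a-1-j)}$.

An \emph{$m$-packing} is an independent family of $m$ classes of size $a$. Let $X_m$ be the number of $m$-packings of $G$, and let $L_m=X_m/\E X_m$. Define
\[
\psi(x)=x+(1-x)\log(1-x)=\sum_{j\ge2}\frac{x^j}{j(j-1)}\qquad(0\le x\le1).
\]
Stirling's formula gives $(n)_{xn}=n^{xn}\ee^{-n\psi(x)+O(\log n)}$. Hence, with $x=am/n$,
\begin{equation}\label{EX}
\E X_m=\frac{(n)_{am}}{d_a^m\,m!}=\exp\big(n(h\vartheta x-\psi(x))+o(n)\big).
\end{equation}
The ratio $\psi(x)/x$ increases from $0$ to $1$. Let $x^*\in[0,1)$ be the point where it equals $h\vartheta$, so that $x^*=0$ when $\vartheta=0$. Let
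\[
m^*=\max\{m:\E X_m\ge \ee^{-\log^2n}\},\qquad R=\frac{m^*}{2N}.
\]
Then $am^*/n\to x^*$, and $X_{m^*+1}=0$ w.o.p. Since $\E X_m\le(\ee\mu/m)^m$, we have $m^*\le3\mu$. In particular, $R$ is bounded if $D$ is. As $x^*<1$, for $m\le m^*$ we have
\begin{equation}\label{incr}
\mu\,\ee^{-Cm/N}\le\mu_a(n-am)\le\mu\,\ee^{-m/N},\qquad
\frac{\E X_m}{\E X_{m+1}}=\frac{m+1}{\mu_a(n-am)}\le \ee^{C(R+1)} .
\end{equation}

A class of size $a-i$ has \emph{deficit} $i$. A \emph{profile} is a sequence $c=(c_i)_{0\le i<a}$ of non-negative integers with $\sum_i(a-i)c_i=n$. It describes the partitions of $[n]$ with $c_i$ classes of deficit $i$. These have $k=\sum_ic_i$ classes and mean deficit $a-n/k$. Let $Z_c$ be the number of colourings of $G$ with profile $c$. If the mean deficit is bounded, then $k\log n\sim hn$ and $\sum_i\log c_i!=k\log n+o(n)$. So \eqref{ratio} gives
\begin{equation}\label{EZ}
\E Z_c=\frac{n!}{\prod_id_{a-i}^{\,c_i}\,c_i!}\le\exp\Big(n\big(h(\vartheta+a-n/k)-1\big)+o(n)\Big),
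\end{equation}
with equality if all deficits are $o(a)$.

The next lemma is a conditional first moment bound. We use the convention $0/0=0$.

\begin{lemma}\label{lfirst}
For $j\le m\le n/a$, we have $\E[L_m/L_j]\le1$. For every profile $c$, we have $\E[Z_c/L_{c_0}]\le\E Z_c$.
\end{lemma}

When $D$ is large, the first moment is accurate for packings.

\begin{lemma}\label{lpack}
Assume that $D\to\infty$. Then $R\to\infty$ and $R\le\log n$. Set $K_0=N\ee^{-R/10}$. Then w.o.p.\ $L_m\ge \ee^{-K_0}$ for all $m\le m^*-K_0$, and also for all $m\le m^*$ with $X_m>0$.
\end{lemma}

Let $i<j$. Suppose that $\E Z_c$ does not increase when one vertex is moved from a class of deficit $i$ to a class of deficit $j+1$. Since $d_u/d_{u-1}=ub^{u-1}$, the formula in \eqref{EZ} then gives
\begin{equation}\label{exch}
c_i\,c_{j+1}\le b^{i-j}(c_{i+1}+2)(c_j+1).
\end{equation}
We call a sequence of profiles \emph{regular} if the mean deficit tends to $1/h-\vartheta$, if $c_0\le m^*$, and if \eqref{exch} holds for all $1\le i<j$. When $\vartheta>0$, we require \eqref{exch} for $i=0$ as well.

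\begin{lemma}\label{lshape}
A regular sequence of profiles satisfies $\sum_ic_i\ee^{Bi}=O(k)$ for every constant $B$. In particular, all deficits are $o(a)$. If in addition $c_i/k\to z_i$ for each $i$, then $z_0\le x^*$, and
\[
\Phi(\ell)=h\sum_i(\vartheta+i)\ell_i-\psi\Big(\sum_i\ell_i\Big)
\]
is positive on $\{\ell:0\le\ell_i\le z_i\text{ for all }i\}$, except at $\ell=0$, at $\ell=z$ and, when $z_0=x^*$, at $\ell=(z_0,0,0,\dots)$.
\end{lemma}

The last lemma is a converse to Lemma \ref{lfirst}: if the conditional first moment is large, then a colouring exists with few extra colours.

\begin{lemma}\label{lcol}
There is $\gamma_0=\gamma_0(p,\vartheta)<1$, equal to $1/5$ when $\vartheta=0$, with the following property. Fix $\gamma\in(\gamma_0,1)$ and let $T=n^\gamma$. Let $c$ be a regular sequence of profiles with $k$ classes, and let $m=c_0$. Then w.o.p.\ the two conditions
\begin{equation}\label{hyp}
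L_m\,\E Z_c\ge \ee^{2T},\qquad X_{m-j}\le \ee^Tn^{aj}X_m\quad(0\le j\le m)
\end{equation}
imply that $\chi\le k+a^3T$.
\end{lemma}

\section{Proof of Theorem \ref{t1}}\label{s4}

We work along a subsequence as in Section \ref{s3}. We prove that $\var(\chi)=O(V_n)$, and that $\var(\chi)=o(V_n)$ unless $\vartheta=0$ and $D$ has a finite positive limit. Since every sequence has such a subsequence, the theorem follows.

Let $T=n^\gamma$ with $\gamma>\vartheta$. The probability that there are $j$ disjoint independent sets of size $a+1$ is at most $\mu_{a+1}^j/j!$, and $\mu_{a+1}=n^{\vartheta+o(1)}$. Taking $j=\lceil T\rceil$, we see that w.o.p.
\begin{equation}\label{over}
\begin{gathered}
\text{every colouring of $G$ has at most $m^*$ classes of size $a$,}\\
\text{and at most $3aT$ vertices in larger classes.}
\end{gathered}
\end{equation}

\medskip\noindent{\bf The case $\vartheta>0$.} Here Lemma \ref{lvar} applies to $\chi$ itself. Since $R\sim x^*a/2$, we may fix $\gamma<1$ larger than $\gamma_0$, $\vartheta$ and $1/2$, and such that $K_0\le T/2$. Put $m_1=\lfloor m^*-K_0\rfloor$. Let $k_1$ be the least number of classes in a profile with $c_0\le m_1$ and $\E Z_c\ge \ee^{3T}$.

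We have $\psi(x)<x^2$ on $(0,1)$, and therefore
\begin{equation}\label{room}
x^*>h\vartheta\ge1-(1/h-\vartheta).
\end{equation}
Consequently, a profile with two consecutive class sizes and mean deficit at least $1/h-\vartheta$ satisfies $c_0\le m_1$. Together with \eqref{EZ}, this shows that $a-n/k_1\to1/h-\vartheta$.

Let $c$ maximize $\E Z_c$ among the profiles with $k_1$ classes and $c_0\le m_1$. The moves in \eqref{exch} do not increase $c_0$, so $c$ is regular. By Lemma \ref{lpack} and Markov's inequality, w.o.p.\ $\ee^{-T/2}\le L_j\le \ee^{T/2}$ for all $j\le m_1$. In view of \eqref{incr}, this implies \eqref{hyp}. Lemma \ref{lcol} gives $\chi\le k_1+a^3T$ w.o.p.

Let $\Sigma$ be the set of partitions of $[n]$ that have at most $k_1+a^3T$ classes and obey the bounds in \eqref{over}. We claim that
\begin{equation}\label{gap}
\sum_{\sigma\in\Sigma}b^{-|\hat\sigma|}\le \ee^{O(a^5T)} .
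\end{equation}
Take $\sigma\in\Sigma$. By removing $O(a^4T)$ vertices we obtain at most $k_1-1$ classes, all of size at most $a$, with at most $m_1$ of size $a$. We can put the vertices back one by one while keeping these three properties, because $(k_1-1)(a-1)+m_1\ge n$ by \eqref{room}. The resulting profile $c'$ has $\E Z_{c'}<\ee^{3T}$, by the minimality of $k_1$.

The expected number of colourings with $n_u$ classes of each size $u$ is $n!/\prod_ud_u^{n_u}n_u!$. Removing a vertex and putting it back as above multiplies the denominator by at most $n^5$. So the partitions with the same class sizes as $\sigma$ contribute $\ee^{O(a^5T)}$ to \eqref{gap}. There are $\ee^{O(\sqrt n)}$ partitions of the integer $n$, and the claim follows.

Now let $S$ be an optimal colouring, chosen by a deterministic rule. Adding $e$ to $G-e$ increases the chromatic number by at most one, and only if $e$ lies inside a class of the chosen colouring of $G-e$. Thus Lemma \ref{lvar} applies with $\Lambda=1$ and $\xi_e=0$. Let $Q$ be the average of the two distributions proportional to $b^{-|\hat\sigma|}$, one on $\Sigma$ and one on all partitions. The logarithm in \eqref{K} is $O(a^5T)$ when $S\in\Sigma$, which holds w.o.p., and it is always at most $\log(2n^n)$. Hence $\var(\chi)=O(a^5T)=o(V_n)$.

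\medskip\noindent{\bf The case $\vartheta=0$.} Now $m^*=o(n/a)$, and we take $T=n^{1/4}$. We first replace $\chi$ by a smoother function.

Let $\varepsilon_n\to0$ sufficiently slowly, and let $\mathcal W$ be the set of integers $k$ with $|a-n/k-1/h|\le\varepsilon_n$. For $k\in\mathcal W$ and $m\le m^*$, let $c(k,m)$ maximize $\E Z_c$ among the profiles with $k$ classes and $c_0=m$. Such profiles exist because $1/h>1$. Define
\[
w_k(m)=\frac{\E Z_{c(k,m)}}{\E X_m},\qquad F_k(G)=\log\sum_{m=0}^{m^*}w_k(m)X_m .
\]

Every sequence of profiles $c(k,m)$ is regular. We claim that it also satisfies $c_1,c_2\asymp k$. By Lemma \ref{lshape}, any subsequential limit $z$ of $c/k$ has $z_0=0$ and mean $1/h>1$. So $z_j>0$ for some $j\ge2$. For any fixed $j\ge2$, we may replace two classes of deficit $j$ by classes of deficits $j-1$ and $j+1$, and optimality gives $z_j^2\le bz_{j-1}z_{j+1}$. Hence $z_1,z_2>0$, as claimed.

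We use two exchanges, each in both directions. The first replaces $a-2$ classes of size $a-1$ by $a-1$ classes of size $a-2$. It changes $\prod_ic_i!$ by a factor $\ee^{O(a)}$, while $\log(d_{a-1}^{\,a-2}/d_{a-2}^{\,a-1})\sim ha^2$. Hence $\log(w_{k+1}(m)/w_k(m))\sim ha^2$, and uniformly in $G$ and in $k,k+1\in\mathcal W$,
\begin{equation}\label{slope}
F_{k+1}-F_k=(1+o(1))\,ha^2 .
\end{equation}
The second replaces two classes of size $a-1$ by classes of sizes $a$ and $a-2$. Since $d_{a-1}^2\asymp d_ad_{a-2}$, it gives $w_k(m+1)/w_k(m)\asymp k/\mu_a(n-am)$. By \eqref{incr}, for $m<m^*$,
\begin{equation}\label{fug}
\frac a{CD}\le\frac{w_k(m+1)}{w_k(m)}\le\lambda:=\frac{Ca}D\,\ee^{CR}=n^{o(1)} .
\end{equation}

We have $F_k\ge\log w_k(0)$, and $\E\ee^{F_k}$ is bounded by \eqref{EZ}. Therefore $\E F_k=n(h(a-n/k)-1)+o(n)$, and the same holds w.o.p.\ for $F_k$. The error term does not depend on the choice of $\varepsilon_n$. By \eqref{slope} there is thus $k_0\in\mathcal W$ with $\E F_{k_0}=O(a^2)$. Moreover, w.o.p.
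\[
\kappa=\min\{k\in\mathcal W:F_k\ge0\}
\]
exists and is at distance at least $\sqrt n$ from the ends of $\mathcal W$. We claim that w.o.p.
\begin{equation}\label{red}
|\chi-\kappa|\le n^{1/3}.
\end{equation}

For the upper bound, let $k=\kappa+\lceil T\rceil$ and let $m$ maximize $w_k(m)X_m$. By \eqref{slope}, we have $L_m\E Z_{c(k,m)}=w_k(m)X_m\ge \ee^{2T}$. By maximality and \eqref{fug}, we have $X_{m-j}\le\lambda^jX_m$. Lemma \ref{lcol} and a union bound over $(k,m)$ give $\chi\le k+a^3T$.

For the lower bound, there are at most $(n+1)^a$ profiles. So Lemma \ref{lfirst} shows that w.o.p.\ $Z_c\le \ee^{T/2}L_{c_0}\E Z_c$ for all of them. If $c$ has $k=\kappa-\lceil T\rceil$ classes and $c_0\le m^*$, this is at most $\ee^{T/2+F_k}<1$. By \eqref{over}, there is then no colouring with $k$ classes of size at most $a$. There is none with fewer such classes either, since classes can be split. Using \eqref{over} again, we get $\chi\ge k-3aT$. This proves \eqref{red}.

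Write $F=F_{k_0}$ and $w=w_{k_0}$. By \eqref{slope} and \eqref{red}, w.o.p.
\[
\chi=k_0-(1+o(1))\frac F{ha^2}+O(n^{1/3}).
\]
Both $\chi$ and $|F|$ are bounded by a power of $n$, and $\E F=O(a^2)$. It follows that
\begin{equation}\label{sd}
\sqrt{\var(\chi)}=(1+o(1))\frac{\sqrt{\var(F)}}{ha^2}+O(n^{1/3}).
\end{equation}

It remains to apply Lemma \ref{lvar} to $F$. Let $P_G(\tau)=w(|\tau|)\ee^{-F(G)}$ for each packing $\tau$ of $G$ with $|\tau|\le m^*$. Let $\pi_e=P_{G-e}(e\in\hat S)$, and let $U_e$ be the number of independent $a$-sets of $G-e$ that contain $e$. Removing the class that contains $e$ from a packing of $G-e$ leaves a packing of $G+e$. Hence, by \eqref{fug},
\[
F(G-e)-F(G+e)=\log\frac1{1-\pi_e}\le\log(1+\lambda U_e).
\]
For $0\le x<1$ we have $\log\frac1{1-x}\le x\big(1+\log\frac1{1-x}\big)$. Since $U_e\le n^a$, the assumption of Lemma \ref{lvar} holds with
\[
\Lambda=1+\log(1+\lambda),\qquad \xi_e=Ca^2\,\mathbf 1(U_e\ge2).
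\]
The expected number of ordered pairs of distinct independent $a$-sets with at least two common vertices is at most
\begin{equation}\label{twosets}
\mu^2\sum_{j=2}^{a-1}\binom aj^2\frac1{\mu_j}\le n^{o(1)},
\end{equation}
by \eqref{pairs}. Therefore $\sum_e\E\xi_e^2\le n^{o(1)}$.

Let $Q$ choose $m\in\{0,\dots,m^*\}$ uniformly, and then a uniform family of $m$ sets of size $a$. Since $P_G(S)\le1/X_{|S|}$, we get
\[
K\le\log n+\E\log(1/L_{|S|}).
\]
We always have $1/L_{|S|}\le\max_m\E X_m\le \ee^\mu$. If $D$ is bounded, then so is $R$, and we obtain
\[
\var(F)\le CND\log^2(a/D)+n^{o(1)} .
\]
This is $O(N\log^2a)$, and it is $o(N\log^2a)$ if $D\to0$. If $D\to\infty$, then Lemma \ref{lpack} gives $K\le2K_0$, and
\[
\var(F)\le C(\log a+R)^2N\ee^{-R/10}+n^{o(1)}=o(N\log^2a).
\]
Since $N(\log a)^2/a^4\asymp V_n$, the conclusion follows from \eqref{sd}. \qed

\subsection{Proof of Lemma \ref{lvar} and Lemma \ref{lfirst}}\label{s41}

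We begin with Lemma \ref{lvar}. Let $\mathcal F_e$ be generated by the states of the pairs before $e$, and put $r_e=\PP(e\in\hat S\mid\mathcal F_e)$. Given $\mathcal F_e$, the families $S$ and $S^{[e]}$ are independent and have the same law. So the left-hand side of \eqref{chaos} equals $\sum_e\E r_e^2$.

Consider the reference law under which $S$ has distribution $Q$ and, given $S$, the pairs outside $\hat S$ are edges independently with probability $p$, while those in $\hat S$ are non-edges. Then $K$ is the relative entropy of the true law of $(S,G)$ with respect to this law. Reveal $S$ first and then the pairs in order. The chain rule and Pinsker's inequality give
\[
K\ge2\sum_e\E\Big[\mathbf 1(e\notin\hat S)\big(\PP(e\in G\mid S,\mathcal F_e)-p\big)^2\Big].
\]
An edge never belongs to $\hat S$, and $\PP(e\in G\mid\mathcal F_e)=p$. Hence
\[
\E\Big[\mathbf 1(e\notin\hat S)\big(\PP(e\in G\mid S,\mathcal F_e)-p\big)\,\Big|\,\mathcal F_e\Big]=p-p(1-r_e)=pr_e .
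\]
By Jensen's inequality, $K\ge2p^2\sum_e\E r_e^2$. This is \eqref{chaos}.

The variance formula used in \cite{C05,BLZ} is, in the present setting, the martingale decomposition
\[
\var(f(G))=pq\sum_e\E\Big(\E\big[f(G+e)-f(G-e)\mid\mathcal F_e\big]\Big)^2 .
\]
Since $P_{G+e}(e\in\hat S)=0$, we have $\E[P_{G-e}(e\in\hat S)\mid\mathcal F_e]=r_e/q$. So the variance is at most $2pq\sum_e(\Lambda^2q^{-2}\E r_e^2+\E\xi_e^2)$, and the lemma follows from \eqref{chaos}. \qed

\medskip
For Lemma \ref{lfirst}, fix a family $\sigma$ of $m$ sets of size $a$, and a subfamily $\tau$ of $j$ sets. By symmetry, $\E[L_m\,g(G)]=\E g(G-\hat\sigma)$ for any function $g\ge0$ that is invariant under relabelling the vertices. Deleting edges does not decrease $L_j$, so
\[
\E\frac{L_m}{L_j}=\E\frac1{L_j(G-\hat\sigma)}\le\E\frac1{L_j(G-\hat\tau)}=\PP(L_j>0)\le1 .
\]
For the second claim, take for $\sigma$ a partition with profile $c$ and for $\tau$ its classes of size $a$. \qed

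\subsection{Proof of Lemma \ref{lpack}}

We need an estimate on overlaps, which also serves for Lemma \ref{lcol}. Fix a family $\sigma$ whose classes have size at most $a$, and a set $V\subseteq[n]$. Let $\pi=(P_1,\dots,P_r)$ be a uniform sequence of disjoint subsets of $V$ with given sizes $u_1,\dots,u_r\in[1,a]$.

A \emph{block} is an intersection of some $P_j$ with a class of $\sigma$ that has at least two vertices. It is \emph{big} if it has at least $0.95a$ vertices, and \emph{small} otherwise. A class of $\pi$ or of $\sigma$ contains at most one big block. Let $J(\pi)$ be the set of $j$ such that $P_j$ contains a big block, and let $\beta(\pi)$ be the number of small blocks.

\begin{lemma}\label{lov}
Fix $\varepsilon>0$. If $u(J):=\sum_{j\in J}u_j\le|V|-\varepsilon n$, then
\[
\E\big[b^{\ov\pi\sigma}2^{\beta(\pi)}\mathbf 1(J(\pi)=J)\big]\le \ee^{O(a^4)}\,\frac{(|\sigma|)_{|J|}}{(|V|)_{u(J)}}\prod_{j\in J}(1+n^{-1/2})\,a^{a-u_j}d_{u_j}.
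\]
\end{lemma}

\begin{proof}
We sum over the possible systems of blocks $B$, each labelled by the index $j(B)$ of the set that contains it. We have $\ov\pi\sigma=\sum_B\binom{|B|}2$. Let $v$ and $v'$ be the total sizes of the big and the small blocks. The probability of a given system is at most $\prod_B(u_{j(B)})_{|B|}/(|V|)_{v+v'}$. Using $(x)_i\ge(x/\ee)^i$ for $i\le x$, we find
\[
(|V|)_{v+v'}\ge(|V|)_{u(J)}\;n^{-(u(J)-v)}\,(\varepsilon n/\ee)^{v'} .
\]
The sum now factorizes. The small blocks contribute at most
\[
\exp\Big(2n^2\sum_{2\le i<0.95a}\big(\ee a^2b^{(i-1)/2}/(\varepsilon n)\big)^i\Big)=\ee^{O(a^4)},
\]
since the term $i=2$ dominates, as in the proof of \eqref{pairs}. For the big blocks, we choose distinct classes of $\sigma$ in $(|\sigma|)_{|J|}$ ways. In a given class, the blocks with label $j$ and size $u_j-i\ge0.95a$ contribute at most
\[
\binom a{u_j-i}\,u_j!\;b^{\binom{u_j-i}2}n^i\le a^{a-u_j}d_{u_j}\big(anb^{-0.95a}\big)^i .
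\]
We have $anb^{-0.95a}=n^{-0.9+o(1)}$, and summing over $i\ge0$ finishes the proof.
\end{proof}

We turn to Lemma \ref{lpack}. For a fixed $A$ and all $m\le\min(AN,m^*)$, \eqref{incr} gives $\E X_{m+1}\ge\E X_m$ once $D$ is large. Hence $m^*\ge AN$, and $R\to\infty$. Also by \eqref{incr}, we have $\E X_m\le(\ee\mu/m)^m\ee^{-m(m-1)/(2N)}$. At $m=m^*$, this yields $R\le\log D+O(1)\le\log n$.

Set $s=\lceil m^*\ee^{1-R/8}\rceil$ and $m=m^*-s$. Then $n^{0.8}\le s=o(m^*/R)$. The ratio $\E X_{j+1}/\E X_j$ decreases by a factor at least $\ee^{1/N}$ at each step, so $\log\E X_j+j^2/(2N)$ is concave in $j$. Comparing with the chord between $0$ and $m^*$, we get
\[
\log\E X_j\ge\frac{j(m^*-j)}{2N}-\log^2n\ge\frac{Rj'}2-\log^2n,\qquad j'=\min(j,m^*-j).
\]
For $s\le j\le m$, we have $\binom mj\le(\ee m^*/j')^{j'}\le \ee^{Rj'/8}$. For $j<s$, we have $\binom mj\le \ee^{Rs/8}$. Therefore
\begin{equation}\label{second}
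\binom mj^2\frac1{\E X_j}\le \ee^{\log^2n}\times
\begin{cases}\ee^{-Rs/4}&\text{if }s\le j\le m,\\ \ee^{Rs/4}&\text{if }j<s.\end{cases}
\end{equation}

Let $\sigma$ be a uniform family of $m$ sets of size $a$, independent of $G$, and let $H=G-\hat\sigma$. The law of $H$ has density $L_m$ with respect to that of $G$. So $X_m(H)>\ee^{-s}\E X_m$ with probability at least $1-\ee^{-s}$.

Call an $m$-packing of $H$ bad if, relative to $\sigma$, it has at least $s$ big blocks or at least $Rs$ small blocks. Given $\sigma$, a family $\pi$ is independent in $H$ with probability $b^{-|\hat\pi|+\ov\pi\sigma}$. Summed over the sets $J$ of size $j$, the bound of Lemma \ref{lov} is at most $\ee^{O(\sqrt n)}\binom mj^2/\E X_j$. By \eqref{second}, the expected number of bad packings is at most
\[
\ee^{O(\sqrt n)}\big(\ee^{-Rs/4}+2^{-Rs}\ee^{Rs/4}\big)\E X_m\le \ee^{-3s}\,\E X_m .
\]
Thus w.o.p.\ $H$ has an $m$-packing that is not bad. Those of its classes that contain no block are independent in $G$. So w.o.p.\ $X_{m_2}\ge1$, where $m_2=m^*-\lceil(R+2)s\rceil$.

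We have $R^2s=O(NR^3\ee^{-R/8})=o(K_0)$. Hence $m_2\ge m^*-K_0$, and \eqref{incr} gives $\E X_j\le \ee^{K_0/2}$ for $m_2\le j\le m^*$. For such $j$, we have $L_j\ge \ee^{-K_0/2}$ whenever $X_j>0$. For $j<m_2$, Lemma \ref{lfirst} shows that w.o.p.\ $L_j\ge \ee^{-K_0/2}L_{m_2}\ge \ee^{-K_0}$. \qed

\subsection{Proof of Lemma \ref{lshape}}

The mean deficit is bounded, so $c_i\asymp k$ for some bounded $i$. If $\vartheta=0$, then $i\ge1$, because $c_0\le m^*=o(k)$. By \eqref{exch}, we have $c_{j+1}\le Cb^{-j}(c_j+1)$ for $j>i$. Since the $c_j$ are integers, this implies $c_{j+1}\le \ee^{-B-1}c_j$ for all $j\ge j_0(B)$. The first claim follows.

Suppose now that $c/k\to z$. Then $z_0\le x^*$, since $c_0\le m^*$. Let $I$ have law $z$, and set $y_i=h(\vartheta+i)$. We have $\E y_I=1$ and
\begin{equation}\label{lc}
z_iz_{j+1}\le b^{i-j}z_{i+1}z_j\qquad(0\le i<j).
\end{equation}
When $\vartheta=0$, the case $i=0$ holds because $z_0=0$. In particular, the support of $z$ is an interval.

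Put $t_s=\PP(I>s)$ and $\eta_s=z_s/t_{s-1}$, with $\eta_s=1$ beyond the support. On the support, $1/\eta_s=\sum_{j\ge0}z_{s+j}/z_s$. So \eqref{lc} shows that $\eta_s$ is non-decreasing, and strictly increasing on the support. It follows that
\[
g_s=\E[y_I-y_s\mid I>s]=h\sum_{j\ge s}\ \prod_{s<i\le j}(1-\eta_i)
\]
is non-increasing as long as $t_s>0$.

Let $\Phi_s=\Phi(z_0,\dots,z_s,0,\dots)$ and $\Phi_{-1}=0$. When $t_s>0$, we have $\Phi_s/t_s=1-\log t_s-\E[y_I\mid I>s]$. Therefore
\[
\frac{\Phi_s}{t_s}-\frac{\Phi_{s-1}}{t_{s-1}}=\eta_sA_s,\qquad A_s=\frac{-\log(1-\eta_s)}{\eta_s}-g_s ,
\]
where the fraction in $A_s$ equals $1$ if $\eta_s=0$. By the monotonicity just proved, $A_s>A_0$ whenever $s\ge1$ and $z_s,t_s>0$.

Next, $\Phi_0=h\vartheta z_0-\psi(z_0)\ge0$, with equality only if $z_0\in\{0,x^*\}$. If $z_0>0$, this gives $A_0\ge0$. If $z_0=0$, then $A_0=y_0\ge0$. We conclude that $\Phi_s>0$ whenever $s\ge1$ and $z_s,t_s>0$.

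Finally, for a given value of $\sum_i\ell_i$, the unique minimizer of $\Phi$ is obtained by filling the coordinates in increasing order. Along this path, $\Phi$ is strictly concave between consecutive corners, and its values at the corners are the $\Phi_s$. Since $\Phi(0)=\Phi(z)=0$, the lemma follows. \qed

\subsection{Proof of Lemma \ref{lcol}}

We take a packing of $G$ and complete it to a colouring by deleting edges. The resulting graph has many colourings. We show that one of them uses few of the deleted edges.

We may assume that $c/k\to z$, and we distinguish two cases.
\begin{itemize}
\item[(a)] $z_0=x^*$. This is always so if $\vartheta=0$. We keep $m=c_0$ and set $\bar u=a-1$.
\item[(b)] $z_0<x^*$. We may assume that $\E Z_c\ge \ee^T$, since otherwise \eqref{hyp} has probability at most $\ee^{-T}$ by Markov's inequality. We redefine $m=0$ and set $\bar u=a$.
\end{itemize}
In both cases, a partition $\sigma$ with profile $c$ splits uniquely into a family $\tau$ of $m$ classes of size $a$ and a family $\rho$ of classes of size at most $\bar u$. Let $W$ be the number of choices for $\rho$ given $\tau$. Put $w=Wb^{-|\hat\rho|}$ and $Y=wX_m=L_m\E Z_c$.

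We have $n^2/\mu_{\bar u}(n-am)=n^{\zeta+o(1)}$, where $\zeta=1-\vartheta$ in case (b), and in case (a)
\[
\zeta=\zeta^*:=-\vartheta-h^{-1}\log(1-x^*).
\]
If $\vartheta=0$, then $\zeta^*=0$, and we set $\gamma_0=1/5$. Suppose that $\vartheta>0$ and that case (a) occurs. Then $z_1>0$ by \eqref{lc}. By Lemma \ref{lshape}, the concave function $x\mapsto\Phi(z_0,x,0,\dots)$ vanishes at $0$ and is positive for small $x>0$. Its derivative at $0$ is $h(1-\zeta^*)$, so $\zeta^*<1$. For $\vartheta>0$, we therefore define $\gamma_0$ as the largest of those numbers among $\vartheta$, $1-\vartheta$, $\zeta^*$ that are less than $1$. In all cases $\gamma>\max(1/5,\vartheta,\zeta)$.

For $y\ge \ee^T$, let $\mathcal A_y$ be the event that $y\le Y<2y$, that the second condition in \eqref{hyp} holds for the present $m$, and that $\chi>k+a^3T$. Since $Y\le n^n$, it suffices to prove that $\PP(\mathcal A_y)=n^{-\omega(1)}$ uniformly in $y$.

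\medskip\noindent{\bf Planting.} On the event $X_m>0$, choose a uniform $m$-packing $\tau$ of $G$, and then a uniform completion $\rho$. Set $\sigma=\tau\cup\rho$ and $H=G-\hat\rho$.

Fix a graph $H_0$ and a colouring $\sigma_0=\tau_0\cup\rho_0$ of $H_0$ with profile $c$. The graphs $G$ with $G-\hat\rho_0=H_0$ have total probability $b^{|\hat\rho_0|}\PP(G=H_0)$. On $\mathcal A_y$, the partition $\sigma_0$ is chosen with probability at most $w/(yW)$. Summing over $\sigma_0$ gives
\[
\PP(\mathcal A_y,\ H=H_0)\le\PP(G=H_0)\,Z_c(H_0)/y .
\]
Consequently
\begin{equation}\label{many}
\PP\big(\mathcal A_y,\ Z_c(H)\le y\ee^{-T/2}\big)\le \ee^{-T/2}.
\end{equation}
It remains to show that w.o.p.\ $\mathcal A_y$ implies $Z_c(H)\le y\ee^{-T/2}$.

For a fixed $\sigma_0$, we have $\PP(\sigma=\sigma_0\mid G)=\mathbf 1(\tau_0\text{ independent})/(WX_m(G))$. Conditioning some pairs outside $\hat\sigma_0$ to be non-edges amounts to deleting them. This leaves the indicator unchanged and does not decrease $X_m(G)$. Thus, for any set $E$ of pairs,
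\begin{equation}\label{dom}
\PP(E\text{ contains no edge of }H\mid\sigma)\le b^{-|E\setminus\hat\sigma|}.
\end{equation}

\medskip\noindent{\bf New sets.} In case (a), call an $a$-set \emph{new} if it is independent in $H$ but not in $G$. A new set $A$ is not a class of $\sigma$. So it has at least one block relative to $\sigma$, and its blocks have size at most $a-1$. Summing over systems of blocks as in Lemma \ref{lov}, and using \eqref{pairs}, we get for the sum over all sets with these two properties
\[
\sum_Ab^{-\binom a2+\ov{\{A\}}\sigma}\le\mu\Big(\exp\Big(2k\sum_{j=2}^{a-1}\binom aj^2\frac1{\mu_j}\Big)-1\Big)\le n^{\vartheta+o(1)} .
\]
By \eqref{dom}, there are $j$ disjoint new sets with probability at most $(n^{\vartheta+o(1)})^j/j!$. So w.o.p.\ any packing of $H$ contains at most $T/a^3$ new sets. From now on we assume this. On $\mathcal A_y$ it implies
\begin{equation}\label{stab}
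X_m(H)\le\sum_{j\le \min(m,T/a^3)}n^{aj}X_{m-j}(G)\le \ee^{2T}X_m(G).
\end{equation}
In case (b), this bound is trivial because $m=0$.

Let $\sigma'=\tau'\cup\rho'$ be any colouring of $H$ with profile $c$. Break the new sets of $\tau'$ into singletons, and give a fresh colour to one end of each edge of $G$ in $\hat\rho'$. This shows that $\chi\le k+T+\ov{\rho'}\sigma$. A block contains at most $a^2/2$ pairs. Hence, on $\mathcal A_y$, the family $\rho'$ has at least $aT$ blocks.

Let $\delta>0$ be a small constant. On $\mathcal A_y$, every $\sigma'$ is then of at least one of three types:
\begin{enumerate}
\item $\rho'$ has at least $aT$ blocks, of which at most $\delta k$ are big;
\item $\rho'$ has more than $\delta k$ big blocks, and more than $\delta k$ classes of $\sigma'$ contain no big block;
\item at most $\delta k$ classes of $\sigma'$ contain no big block.
\end{enumerate}
Let $Z^{(1)},Z^{(2)},Z^{(3)}$ be the numbers of colourings of these types.

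\medskip\noindent{\bf Type 1.} For fixed $\sigma_0,\tau',\rho'$, the contribution to $\E[Z^{(1)}/X_m(H)]$ is
\[
\E\,\frac{\mathbf 1(\tau_0\text{ independent in }G)\,\mathbf 1(\tau'\cup\rho'\text{ independent in }G-\hat\rho_0)}{W\,X_m(G)\,X_m(G-\hat\rho_0)} .
\]
The pairs in $\hat\rho'\setminus\hat\sigma_0$ lie outside $\hat\tau_0\cup\hat\tau'$, and deleting them does not decrease the denominator. As in \eqref{dom}, we get an upper bound by dropping the condition on $\rho'$ and multiplying by $b^{-|\hat\rho'|+\ov{\rho'}{\sigma_0}}$. What remains of the expectations sums to at most $1$ over $\sigma_0$ and $\tau'$. Hence
\[
\E\frac{Z^{(1)}}{X_m(H)}\le w\,\max_{\sigma_0,\tau'}\E_{\rho'}\big[b^{\ov{\rho'}{\sigma_0}}\mathbf 1(\text{type 1})\big],
\]
where $\rho'$ is a uniform completion of $\tau'$.

Let $n'=n-am-\delta ka$. We apply Lemma \ref{lov} and sum over $|J|\le\delta k$, using that $2^{\beta(\rho')+|J|}\ge2^{aT}$ for type 1. The last expectation is then at most
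\[
2^{-aT}\ee^{O(a^4)}\prod_j\Big(1+4n\,\frac{a^{a-u_j}d_{u_j}}{(n')^{u_j}}\Big),
\]
where the $u_j$ are the class sizes of $\rho'$. They lie between $a-o(a)$ and $\bar u$. In this range $a^{a-u}d_u/(n')^u$ increases with $u$. So the product is at most $\exp(n^{\zeta+O(\delta)+o(1)})$, which is at most $\ee^T$ for small $\delta$. Thus $\E[Z^{(1)}/X_m(H)]\le w\ee^{-5T}$. By Markov's inequality and \eqref{stab}, w.o.p.\ the event $\mathcal A_y$ implies
\begin{equation}\label{Z1}
Z^{(1)}\le \ee^{-2T}Y .
\end{equation}

\medskip\noindent{\bf Type 2.} By \eqref{dom}, the conditional expectation of $Z^{(2)}$ given $\sigma$ is at most
\[
\E Z_c\cdot\E_{\sigma'}\big[b^{\ov{\sigma'}\sigma}\mathbf 1(\text{type 2})\big],
\]
where $\sigma'$ is a uniform partition with profile $c$. By \eqref{EZ}, we have $\E Z_c=\ee^{o(n)}$.

We apply Lemma \ref{lov} with $V=[n]$ and $\varepsilon=\delta/2$. There are at most $2^k=\ee^{o(n)}$ sets $J$, and $\prod_ja^{a-u_j}=\ee^{O(k\log a)}=\ee^{o(n)}$. If $J$ contains $\ell_ik$ classes of deficit $i$, its contribution is therefore at most
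\[
\ee^{o(n)}\frac{n^{u(J)}}{(n)_{u(J)}}\prod_{j\in J}\frac n{\mu_{u_j}}=\ee^{-n\Phi(\ell)+o(n)} .
\]
Any limit point $\ell$ of such vectors satisfies $0\le\ell\le z$ and $\delta\le\sum_i\ell_i\le1-\delta$. In case (a) it also satisfies $\sum_{i\ge1}\ell_i\ge\delta$. By Lemma \ref{lshape}, $\Phi$ is positive at each limit point, and the tail bound there allows us to pass to the limit in $\Phi$. So $\Phi(\ell)$ is bounded away from zero, and $\E Z^{(2)}\le \ee^{-\Omega(n)}$. Thus $Z^{(2)}=0$ w.o.p.

\medskip\noindent{\bf Type 3.} Suppose that exactly $t\le\delta k$ classes of $\sigma'$ contain no big block. The big blocks match the other classes of $\sigma'$ with all but $t$ classes of $\sigma$. Let $\Delta_t$ be the largest total deficit of $t$ classes of the profile $c$. We enumerate the choices for $\sigma'$, weighted by the probability in \eqref{dom}.

Choose the unmatched classes of $\sigma$, in at most $k^t$ ways. Choose the vertices of the matched classes of $\sigma$ that lie outside the big blocks. If there are $s$ of them, this can be done in at most $n^s/s!$ ways. Call these vertices, and those of the unmatched classes of $\sigma$, \emph{free}. Choose the set $V'$ of free vertices that form the unmatched classes of $\sigma'$, in at most $2^{s+ta}$ ways.

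Since $|V'|\le ta$, at least $s-\Delta_t$ free vertices remain. Each of them joins a big block that lies in a class of $\sigma$ other than its own, and must have no neighbour in it. This gives a factor at most $kb^{-0.95a}\le n^{-4/5}$ per vertex. After summing over $s$, the choices made so far have total weight at most
\[
k^t\,2^{ta}\,n^{\Delta_t}\exp(2n^{1/5}).
\]

It remains to choose the unmatched classes of $\sigma'$ inside $V'$. There are at most $a^t$ choices for their sizes. We build a class of size $u=a-i$ one vertex at a time. A small block of size $j$ saves a factor $b^{\binom j2}\le(b^{0.475a})^{j-1}$ in \eqref{dom}. We charge a factor $b^{0.475a}=n^{0.95+o(1)}$ to each vertex taken from a class of $\sigma$ that has already been visited. There are at most $a^2$ such vertices to choose from, and at most $ta$ others. With $M=ta+n^{0.96}$, the weight of the class is thus at most
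\[
M^u/d_u\le2\mu_u(M/n)^u\le n^{2+2i}(M/n)^{a/2}.
\]
Since $a\ge\log n$, we obtain
\[
\E Z^{(3)}\le\exp(2n^{1/5})\Big(1+\sum_{1\le t\le\delta k}\big(n^{C+3\Delta_t/t-\frac12\log(n/M)}\big)^t\Big).
\]

By Jensen's inequality and Lemma \ref{lshape}, we have $\exp(400\Delta_t/t)\le Ck/t$. Considering separately $ta\ge n^{0.96}$ and $ta<n^{0.96}$, we also have $\log(k/t)\le30\log(n/M)+C$. So the exponent of $n$ above is at most $C-\frac14\log(n/M)$, with $C$ independent of $\delta$. As $n/M\ge1/(2\delta)$, this is at most $-1$ for small $\delta$. Hence $\E Z^{(3)}\le2\exp(2n^{1/5})$, and $Z^{(3)}\le \ee^{T/4}$ w.o.p.

\medskip
Combining this with \eqref{Z1}, w.o.p.\ the event $\mathcal A_y$ implies
\[
Z_c(H)\le2y\ee^{-2T}+\ee^{T/4}\le y\ee^{-T/2}.
\]
By \eqref{many}, the proof is complete. \qed

\section{Proof of Theorem \ref{t2}}\label{s5}

The upper bounds were proved in Section \ref{s4}. For the lower bound, we may assume that $\vartheta=0$ and that $D$ has a finite positive limit. By \eqref{sd}, it suffices to show that $\var(F)=\Omega(N\log^2a)$.

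As in \cite{H21,HR}, we plant one independent set. Let $A$ be a uniform $a$-subset of $[n]$, independent of $G$, and let $G_A$ be obtained by deleting the edges inside $A$. The law of $G_A$ has density $X_1/\mu$ with respect to that of $G$. Hence
\[
\mathrm{Cov}(F,X_1)=\mu\,\E\big[F(G_A)-F(G)\big],
\]
and the difference on the right is non-negative.

Let $\mathcal B$ be the event that $X_{m^*}=0$ and that $A$ is disjoint from all independent $a$-sets of $G$. Since $R$ is bounded, \eqref{incr} gives $\E X_{m^*}=o(1)$. Also $X_1\le2\mu$ with probability at least $1/2$. Therefore
\[
\PP(\mathcal B)\ge\frac12\Big(1-\frac{2\mu a}{n-a}\Big)^a-o(1)=\frac12\,\ee^{-2D}-o(1).
\]
On $\mathcal B$, adding $A$ to a packing of $G$ gives a packing of $G_A$ with at most $m^*$ classes. By the lower bound in \eqref{fug}, we then have $F(G_A)-F(G)\ge\log a-O(1)$. It follows that $\mathrm{Cov}(F,X_1)=\Omega(\mu\log a)$.

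Two $a$-sets with at most one common vertex have no pair in common. So \eqref{twosets} gives $\var(X_1)\le\mu+n^{o(1)}\le2\mu$. By the Cauchy--Schwarz inequality,
\[
\var(F)\ge\frac{\mathrm{Cov}(F,X_1)^2}{\var(X_1)}=\Omega(\mu\log^2a)=\Omega(N\log^2a).
\]
This proves Theorem \ref{t2}. \qed

\begin{thebibliography}{99}
\bibitem{AC} D. Achlioptas and A. Coja-Oghlan. Algorithmic barriers from phase transitions. \emph{Proc. 49th FOCS}, 793--802, 2008.
\bibitem{AS} N. Alon and J. Spencer. \emph{The Probabilistic Method}, 4th edition. Wiley, 2016.
\bibitem{B88} B. Bollob\'as. The chromatic number of random graphs. \emph{Combinatorica} 8:49--55, 1988.
\bibitem{B04} B. Bollob\'as. How sharp is the concentration of the chromatic number? \emph{Combin. Probab. Comput.} 13:115--117, 2004.
\bibitem{BLZ} C. Bordenave, G. Lugosi and N. Zhivotovskiy. Noise sensitivity of the top eigenvector of a Wigner matrix. \emph{Probab. Theory Related Fields} 177:1103--1135, 2020.
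\bibitem{C05} S. Chatterjee. \emph{Concentration inequalities with exchangeable pairs}. PhD thesis, Stanford University, 2005.
\bibitem{C14} S. Chatterjee. \emph{Superconcentration and Related Topics}. Springer, 2014.
\bibitem{Ch} W.-K. Chen. A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses. Preprint, 2023.
\bibitem{H18} A. Heckel. The chromatic number of dense random graphs. \emph{Random Structures Algorithms} 53:140--182, 2018.
\bibitem{H21} A. Heckel. Non-concentration of the chromatic number of a random graph. \emph{J. Amer. Math. Soc.} 34:245--260, 2021.
\bibitem{HP} A. Heckel and K. Panagiotou. Colouring random graphs: Tame colourings. arXiv:2306.07253.
\bibitem{HR} A. Heckel and O. Riordan. How does the chromatic number of a random graph vary? \emph{J. London Math. Soc.} 108:1769--1815, 2023. Numbering as in arXiv:2103.14014.
\bibitem{IMR} R. Impagliazzo, C. Moore and A. Russell. An entropic proof of Chang's inequality. \emph{SIAM J. Discrete Math.} 28:173--176, 2014.
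\bibitem{MNSZ} E. Mossel, J. Niles-Weed, N. Sun and I. Zadik. A second moment proof of the spread lemma. Preprint, 2022.
\bibitem{Sc} A. Scott. On the concentration of the chromatic number of random graphs. arXiv:0806.0178.
\bibitem{SS} E. Shamir and J. Spencer. Sharp concentration of the chromatic number on random graphs $G_{n,p}$. \emph{Combinatorica} 7:121--129, 1987.
\bibitem{SW} E. Surya and L. Warnke. On the concentration of the chromatic number of random graphs. \emph{Electron. J. Combin.} 31:P1.44, 2024.
\bibitem{Va} P. Valettas. On the tightness of Gaussian concentration for convex functions. arXiv:1706.09446.
\bibitem{Y} Z. Yan. Exponential tails for factors and the chromatic number of random graphs. arXiv:2609.12700.
\end{thebibliography}

\end{document}
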